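# Negative algebraic K-theory of C\*-algebras is not homotopy invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rosenberg conjectured that the negative algebraic K-groups of C\*-algebras are homotopy invariant. We disprove this in every degree $n\le -3$. In degree $-3$ the conjecture fails for the CAR algebra, the Jiang–Su algebra and every $\mathrm{II}_1$ factor. In every even degree $n\le -4$ it fails for the $c_0$-sum of the matrix algebras. In every odd degree $n\le-5$ it fails for an explicit type I algebra.

## 1. Introduction

We write $K_n$ for algebraic K-theory and $K_n^{\rm top}$ for operator K-theory. For a C\*-algebra $A$, put $CA=C_0((0,1],A)$ and $SA=C_0((0,1),A)$.

**Conjecture** (Rosenberg [R97, Conjecture 2.2], going back to [R90]). For every C\*-algebra $A$ and every $n\le0$, the map $K_n(A)\to K_n(C([0,1],A))$ is an isomorphism.

By excision, this says that $K_n(CA)=0$.

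### Previous results

The case $n=0$ is classical. The conjecture is also known in the following cases.

* For stable algebras it holds by Karoubi [K] and Suslin–Wodzicki [SW]. The real case is due to Karoubi–Wodzicki [KW].
* For properly infinite algebras it holds by Cortiñas–Phillips [CP].
* For commutative algebras it holds by Cortiñas–Thom [CT12], after Friedlander–Walker [FW]. The real case is due to Aoki [A1].
* For $n=-1$ it holds for all algebras, and even for all Banach rings, by Aoki [A2].

Aoki also showed that the analogue for Banach algebras fails for $n\le-2$ [A3, §7.3]. For C\*-algebras, these works leave the conjecture open in every degree $n\le-2$.

### New results

**Theorem A.** *Let $A$ be a unital C\*-algebra with a tracial state. Suppose that $A$ contains a unital copy of the CAR algebra $M_{2^\infty}$ or of the Jiang–Su algebra $\mathcal Z$. Then $K_{-3}(CA)$ contains an element of infinite order.*

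To state the second theorem, let the circle group $\mathbb T$ act on $S^2$ by rotation about the poles, and diagonally on $Y_k=(S^2)^{k^3}$. Put $u_z=\operatorname{diag}(z,z^2,\dots,z^k)\in M_k=M_k(\mathbb C)$ and
$$N_k=\{f\in C(Y_k,M_k):\ f(zy)=u_zf(y)u_z^*,\ \ f|_{Y_k^{\mathbb T}}=0\}.$$
Infinite direct sums of C\*-algebras are always $c_0$-sums.

**Theorem B.** *The group $K_n(CB)$ contains an element of infinite order in each of the following cases:*

1. *$B=\bigoplus_k M_k$, and $n\le-4$ is even;*
2. *$B=\bigoplus_k N_k$, and $n\le-5$ is odd.*

Thus the single separable nuclear C\*-algebra $M_{2^\infty}\oplus\bigoplus_kM_k\oplus\bigoplus_kN_k$ violates the conjecture in all degrees $n\le-3$, even rationally. The only degree that we leave undecided is $n=-2$.

Complex C\*-algebras are also real C\*-algebras, so the real form of the conjecture fails too. So does the negative-degree part of the discreteness conjecture [A3, Conjecture 7.1], since it implies Rosenberg's conjecture.

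For two standard classes of algebras we obtain a complete answer.

**Corollary C.** *A von Neumann factor satisfies Rosenberg's conjecture if and only if it is not of type $\mathrm{II}_1$. A unital simple exact $\mathcal Z$-stable C\*-algebra satisfies it if and only if it has no tracial state.*

*Proof.* A $\mathrm{II}_1$ factor contains $M_{2^\infty}$ unitally, and a unital $\mathcal Z$-stable algebra contains $\mathcal Z$ unitally. Theorem A therefore gives the failures.

Any other factor is a matrix algebra or is properly infinite. A unital simple exact $\mathcal Z$-stable algebra without a tracial state is purely infinite [Rø04], hence properly infinite. These cases are covered by [CT12] and [CP, Theorem 3.2]. ∎

### Method

We use a principle that also underlies the work of Cortiñas and Thom in [CT08]. Stabilization by an operator ideal forces homotopy invariance. The defect of the comparison map $K\to K^{\rm top}$ can then be studied as a homology theory in its own right, and this theory vanishes on the compact operators $\mathcal K$. The C\*-algebraic form of this vanishing, which is the form we need, is due to Karoubi, Higson and Suslin–Wodzicki [K, H, SW].

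We apply this vanishing to algebras that are not stable, by attaching a copy of $\mathcal K$ at infinity. The defect theory does not see this copy. Consequently a projection that does not vanish at infinity defines a class that does (Lemma 2.2).

For Theorem A we push such a class to zero along a homotopy, and a curvature estimate shows that the class was nonzero. For Theorem B we show that homotopy invariance would allow us to add up unboundedly many such classes. This contradicts the fact that an algebraic K-class involves only finitely many elements of the algebra.

## 2. The relative theory

Let $K(P)$ be the nonconnective K-theory spectrum of a possibly nonunital ring $P$. It commutes with filtered colimits, and its negative homotopy groups are countable when $P$ is countable. We use three known results.

**(K1)** $K$ sends extensions of C\*-algebras to fibre sequences. It sends corner inclusions $A\to M_k(A)$ to equivalences. See [SW, Corollary 10.4] and [CP, Lemma 3.1].

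**(K2)** There are natural isomorphisms $K_j(A\otimes\mathcal K)\cong K_j^{\rm top}(A)$ for all $j\in\mathbb Z$. See [K] and [SW, Theorem 10.9].

**(K3)** For $j<0$, the functor $X\mapsto K_j(C(X))$ is homotopy invariant on compact Hausdorff spaces [CT12, Theorem 1.2]. Together with (K1), this gives $K_j(CG)=0$ for $j<0$ and $G=M_k,\ SM_k,\ SSM_k$.

Define
$$R(A)=\operatorname{fib}\big(K(A)\to K(A\otimes\mathcal K)\big),\qquad R_j=\pi_jR,$$
using the map $a\mapsto a\otimes e_{11}$. By (K2) there is a natural exact sequence
$$K_{j+1}(A)\xrightarrow{c}K^{\rm top}_{j+1}(A)\xrightarrow{\kappa}R_j(A)\to K_j(A)\xrightarrow{c}K_j^{\rm top}(A).\tag{1}$$

For odd $j$ we regard $\kappa$ as a map $K_0(A)\to R_j(A)$, by Bott periodicity. The negative K-groups of $\mathbb C$ vanish, so
$$R_j(M_k)=\mathbb Z\cdot\kappa[e_{11}]\cong\mathbb Z\qquad(j\le-3\text{ odd}).\tag{2}$$
Since $K_*^{\rm top}(CA)=0$, we also have
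$$R_j(CA)=K_j(CA).\tag{3}$$

The functor $R$ inherits (K1). In particular it preserves finite direct sums. Hence $(\varphi+\psi)_*=\varphi_*+\psi_*$ for \*-homomorphisms $\varphi,\psi$ with orthogonal ranges.

We write $\partial$ for the boundary maps of the extension $0\to SG\to CG\to G\to0$.

**Lemma 2.1.** *If $K_j(CG)=0$, then homotopic \*-homomorphisms into $G$ induce the same map on $R_j$, and $\partial:R_j(G)\to R_{j-1}(SG)$ is injective.*

*Proof.* By (3), $R_j(CG)=0$. So the inclusion of constants $G\to C([0,1],G)$ is an isomorphism on $R_j$, and every evaluation induces its inverse. The second claim follows from exactness. ∎

All our classes come from the next lemma.

**Lemma 2.2.** *Let $0\to I\to E\to\mathcal K\to0$ be an extension of C\*-algebras, let $p\in E$ be a projection, and let $j$ be odd. There is $v\in R_j(I)$ such that*
$$(\pi|_I)_*v=\kappa[\pi(p)]$$
*for every \*-homomorphism $\pi:E\to G$.*

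*Proof.* Up to the flip, the map $\mathcal K\to\mathcal K\otimes\mathcal K$ defining $R(\mathcal K)$ is the corner inclusion $\mathbb C\to\mathcal K$ tensored with $\mathcal K$. By (K2) it is an equivalence on $K$. So $R(\mathcal K)=0$, and $R_j(I)\to R_j(E)$ is an isomorphism. Let $v$ be the preimage of $\kappa[p]$. ∎

## 3. Traces vanish on $K_{-2}$

In this section $A$ is a unital C\*-algebra with a tracial state $\tau$. We extend $\tau$ to matrices without normalizing, and put $\|x\|_2^2=\tau(x^*x)$.

For a smooth projection $p:\mathbb T^2\to M_N(A)$, set
$$\operatorname{Ch}(p)=\int_{\mathbb T^2}\tau\big(p\,[\partial_{\theta_1}p,\partial_{\theta_2}p]\big)\,d\theta_1d\theta_2 .$$
This is the pairing with a cyclic 2-cocycle [Co, Chapter III]. It therefore defines a homomorphism $\operatorname{Ch}:K_0(C(\mathbb T^2)\otimes A)\to\mathbb C$.

For $A=\mathbb C$ the following lemma is well known, also in the physics of Chern insulators [CMST, KF]. We need it for an arbitrary trace.

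**Lemma 3.1.** *If $e\in M_N(A[z_1^{\pm1},z_2^{\pm1}])$ is idempotent, then $\operatorname{Ch}[e|_{\mathbb T^2}]=0$.*

*Proof.* Put $z_j=\exp(w_j)$ and $w_j=r_j+i\theta_j$, and regard $e$ as a holomorphic function of $w\in\mathbb C^2$. In this proof, $\partial_j$ and $\bar\partial_j$ denote $\partial/\partial w_j$ and $\partial/\partial\bar w_j$.

The element $(e+e^*-1)^2=1+(e-e^*)^*(e-e^*)$ is invertible. The range projection of $e$ is $p=e(e+e^*-1)^{-1}$. It is smooth in $w$ and satisfies $ep=p$ and $pe=e$. For each $r\in\mathbb R^2$, the projection $p(r,\cdot)$ represents the class $[e|_{\mathbb T^2}]$. Put $\lambda=|\operatorname{Ch}[e|_{\mathbb T^2}]|$.

*Step 1: a bound for the integrand.* Differentiate $p=ep$ and multiply on the left by $1-p$. Since $(1-p)e=0$, we get
$$(1-p)\bar\partial_jp=0,\qquad (1-p)\partial_jp=(1-p)(\partial_je)p=:\beta_j.$$
The derivative of a projection is off-diagonal with respect to that projection. Moreover, the adjoint of the first identity is $(\partial_jp)(1-p)=0$. Hence $\partial_jp=\beta_j$ and $\bar\partial_jp=\beta_j^*$, so $\partial_{\theta_j}p=i(\beta_j-\beta_j^*)$. It follows that
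$$\big|\tau(p[\partial_{\theta_1}p,\partial_{\theta_2}p])\big|=|\tau(\beta_1^*\beta_2-\beta_2^*\beta_1)|\le\|\beta_1\|_2^2+\|\beta_2\|_2^2.\tag{4}$$

*Step 2: a potential.* Put
$$\phi=\tau\log(1+e^*e),\qquad G=(1+e^*e)^{-1},\qquad G'=(1+ee^*)^{-1}=1-eGe^*.$$
Fix $j$ and let $a=\partial_je$. Then $\bar\partial_j\phi=\tau(Ga^*e)$, and
$$\partial_j\bar\partial_j\phi=\tau(Ga^*a)-\tau(Ge^*aGa^*e)=\tau(Ga^*G'a)=\|x\|_2^2,$$
where $x=G'^{1/2}aG^{1/2}$.

Since $(1-p)e=0$, we have $(1-p)G'^{-1/2}=1-p$. Therefore $\beta_j=(1-p)\,x\,G^{-1/2}p$. Also
$$\|G^{-1/2}p\|^2=\|p+(ep)^*(ep)\|\le2.$$
This gives
$$\|\beta_j\|_2^2\le2\,\partial_j\bar\partial_j\phi=\tfrac12(\partial_{r_j}^2+\partial_{\theta_j}^2)\phi.\tag{5}$$

*Step 3: growth.* Let $F(r)=\int_{\mathbb T^2}\phi\,d\theta_1d\theta_2$. Integrating (4) and (5) gives $\Delta F\ge2\lambda$ on $\mathbb R^2$. Since $e$ is a Laurent polynomial, there is a constant $C$ with $0\le F(r)\le C(1+|r|)$.

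Suppose that $\lambda>0$. Then $F(r)-\lambda|r|^2/4$ tends to $-\infty$ at infinity, so it attains a maximum. But its Laplacian is everywhere at least $\lambda$, which is impossible at a maximum. Hence $\lambda=0$. ∎

**Proposition 3.2.** *The composite $K_{-2}(A)\xrightarrow{c}K_0(A)\xrightarrow{\tau}\mathbb R$ is zero. Consequently $\kappa[1_A]\in R_{-3}(A)$ has infinite order.*

*Proof.* For a $\mathbb C$-algebra $P$, consider the algebraic Toeplitz extension
$$0\to M_\infty(P)\to P\otimes\mathbb C\langle s,s^*\rangle/(s^*s-1)\to P[z^{\pm1}]\to0 .$$
For $j\le0$, its boundary map $K_j(P[z^{\pm1}])\to K_{j-1}(P)$ is surjective, because multiplication by $[z]$ is a section up to sign. This is Bass's fundamental theorem in the form given by Loday [L]. Applying it in both variables gives a surjection
$$d^{\rm alg}:K_0(A[z_1^{\pm1},z_2^{\pm1}])\to K_{-2}(A).$$

The boundary maps in algebraic K-theory of the C\*-algebraic Toeplitz extension give, in the same way, a map
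$$d:K_0(C(\mathbb T^2)\otimes A)\to K_{-2}(A\otimes\mathcal K\otimes\mathcal K)\cong K_0(A).$$
It is natural for all \*-homomorphisms. The algebraic extension maps to the C\*-algebraic one, so
$$c(d^{\rm alg}y)=d(y|_{\mathbb T^2}).\tag{6}$$

The group $K_0(C(\mathbb T^2)\otimes A)$ is generated by two kinds of classes.

* The first kind consists of the classes pulled back from one of the two circles. Clearly $\operatorname{Ch}$ vanishes on them. So does $d$, because the Toeplitz extension splits over the constant functions.
* The second kind consists of the products $b\times x$, where $b$ is the Bott class and $x\in K_0(A)$. We have $\operatorname{Ch}(b\times x)=\gamma\,\tau(x)$ for a universal constant $\gamma\ne0$. The map $x\mapsto d(b\times x)$ is a natural endomorphism of $K_0$. Projections over $A$ correspond to \*-homomorphisms $\mathbb C\to M_N(A)$, so this endomorphism is multiplication by a fixed integer.

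Hence $\tau\circ d$ is a scalar multiple of $\operatorname{Ch}$. Lemma 3.1, equation (6) and the surjectivity of $d^{\rm alg}$ now give $\tau\circ c=0$. The last assertion follows from (1), since $\tau(1_A)=1$. ∎

## 4. Proof of Theorem A

By (3) and Proposition 3.2, it suffices to show that $\kappa[1_A]$ lies in the image of
$$(\mathrm{ev}_1)_*:R_{-3}(CA)\to R_{-3}(A).$$

The hypothesis on $A$ enters through the following lemma.

**Lemma 4.1.** *There are $h\in A$ with $0\le h\le1$, pairwise orthogonal positive elements $b_1,b_2,\ldots\in A$, and numbers $\eta_i>0$, with the following property. For each closed interval $J$ of length at most $\eta_i$, there is $y\in b_iA$ such that*
$$y^*y\,g(h)=g(h)\quad\text{for all }g\in C(\mathbb R)\text{ vanishing outside }J.$$

*Proof.* It suffices to treat $M_{2^\infty}$ and $\mathcal Z$.

In $M_{2^\infty}=\bigotimes_{r\ge1}M_2$, let $d_r$ be the projection $e_{11}$ in the $r$-th factor. Put
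$$h=\sum_r2^{-r}d_r,\qquad b_i=(1-d_1)\cdots(1-d_{i-1})d_i,\qquad\eta_i=2^{-i-2}.$$
The minimal diagonal projections of the first $i+2$ factors commute with $h$. They correspond to the closed dyadic subintervals of $[0,1]$ of length $\eta_i$, and on each of these projections $h$ has spectrum in the corresponding interval.

At most three of these intervals meet $J$. Let $q$ be the sum of the corresponding projections. Then $qg(h)=g(h)$, and $\tau(q)\le 3\eta_i<\tau(b_i)$. Take a partial isometry $y\in M_{2^{i+2}}$ with $y^*y=q$ and $yy^*\le b_i$.

For $\mathcal Z$ we use two facts from [Rø04, Theorem 2.1 and Corollary 4.6]. First, there is $h$ with $0\le h\le1$ whose spectral measure for the unique trace is Lebesgue measure. Second, $\mathcal Z$ has strict comparison: for positive $a,b$, the inequality $d_\tau(a)<d_\tau(b)$ implies $a\precsim b$. Here $d_\tau(a)=\lim_k\tau(a^{1/k})$. When $a\precsim b$, we have $(a-1)_+=x^*bx$ for some $x$ [Rø92, Proposition 2.4].

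Let the $b_i$ be nonzero positive functions of $h$ with disjoint supports, and put $\eta_i=d_\tau(b_i^2)/3$. Given $J$, choose a continuous function $f\ge0$ that equals $2$ on $J$ and is supported in an interval of length $2\eta_i$. Then $(f(h)-1)_+=x^*b_i^2x$ for some $x$. Take $y=b_ix$. ∎

Define $H\in C([0,1],A)$ by $H(t)=h+2t-1$. Then $H(0)\le0$ and $H(1)\ge1$.

**Lemma 4.2.** *There are numbers $\delta_j\in(0,1)$ and elements $w_j\in C([0,1],A)$, for $j\ge2$, such that $w_i^*w_j=0$ for $i\ne j$ and*
$$w_j^*w_j\,g(H)=g(H)\quad\text{for all }g\in C(\mathbb R)\text{ vanishing outside }[0,\delta_j].$$

*Proof.* Fix $j$. Choose $\delta_j\in(0,1)$ and a positive integer $N$ with $\delta_j+4/N\le\min(\eta_{2j},\eta_{2j+1})$. Let $\lambda_0,\dots,\lambda_N$ be the piecewise linear partition of unity on $[0,1]$ with nodes $l/N$.

Let $g$ be as in the statement, and suppose $\lambda_l(t)\ne0$. Then $x\mapsto g(x+2t-1)$ vanishes outside
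$$J_l=\Big[1-\tfrac{2l+2}{N},\ 1-\tfrac{2l-2}{N}+\delta_j\Big],$$
an interval of length $\delta_j+4/N$. Apply Lemma 4.1 to $J_l$ to obtain $y_l$, taking $y_l\in b_{2j}A$ for even $l$ and $y_l\in b_{2j+1}A$ for odd $l$. Put
$$w_j(t)=\sum_l\lambda_l(t)^{1/2}y_l .$$

At each $t$, at most two consecutive indices contribute, and $y_l^*y_{l+1}=0$. So $w_j(t)^*w_j(t)=\sum_l\lambda_l(t)y_l^*y_l$, and this acts as the identity on $g(H(t))$. The orthogonality of the $b_i$ gives $w_i^*w_j=0$ for $i\ne j$. ∎

*Proof of Theorem A.* Define
$$E=\{f\in C([0,1],\mathcal K):\text{ for each }j\ge2,\text{ row }j\text{ and column }j\text{ of }f\text{ vanish on }[\delta_j,1]\}.$$
This is a C\*-algebra. Evaluation at $0$ maps $E$ onto $\mathcal K$, because its image contains all matrix units. Let $I$ be its kernel.

The algebra $E$ contains the constant projection $e_{11}$ and has the character $\chi(f)=f_{11}(1)$. Lemma 2.2 gives $v\in R_{-3}(I)$ with
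$$\chi_*v=\kappa[1]\in R_{-3}(\mathbb C).\tag{7}$$

Extend each $f\in I$ continuously to $\mathbb R$, by $0$ on $(-\infty,0]$ and by $f(1)$ on $[1,\infty)$. Consider the columns
$$W_1=\begin{pmatrix}1\\0\end{pmatrix},\qquad W_j=\begin{pmatrix}0\\w_j\end{pmatrix}\quad(j\ge2).$$
On the C\*-subalgebra $I_k=I\cap C([0,1],M_k)$, define
$$\Phi(f)=\sum_{i,j\le k}W_i\,f_{ij}(H)\,W_j^*\ \in\ M_2(C([0,1],A)).$$

By Lemma 4.2, $W_i^*W_j=0$ for $i\ne j$, and $W_j^*W_jf_{jl}(H)=f_{jl}(H)$ for all $j,l$. Hence $\Phi$ is a \*-homomorphism on each $I_k$, and in particular it is contractive. The union of the $I_k$ is dense in $I$, so $\Phi$ extends to $I$.

Since $H(0)\le0$, we have $\Phi(f)(0)=0$. Since $H(1)\ge1$, we have $\Phi(f)(1)=\chi(f)\operatorname{diag}(1_A,0)$. Thus $\Phi$ maps $I$ into $M_2(CA)$. By (7), the class
$$\Phi_*v\in R_{-3}(M_2(CA))\cong R_{-3}(CA)=K_{-3}(CA)$$
is sent by $\mathrm{ev}_1$ to $\kappa[1_A]\in R_{-3}(A)$. By Proposition 3.2 it has infinite order. ∎

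## 5. Proof of Theorem B

Throughout this section $m=n+1\le-3$. For $w\in R_m(\bigoplus_kB_k)$, we write $w_k$ for its image in $R_m(B_k)$.

### 5.1. Three lemmas on $c_0$-sums

**Lemma 5.1.** *Let $D_k=M_k$ if $m$ is odd, and $D_k=SM_k$ if $m$ is even. There is $v\in R_m(\bigoplus_kD_k)$ such that every $v_k$ has infinite order.*

*Proof.* Suppose first that $m$ is odd. Regard $M_k$ as the upper left corner of $\mathcal K$. Let $E\subset\prod_kM_k$ consist of the sequences that converge in $\mathcal K$. Taking the limit gives an extension
$$0\to\bigoplus_kM_k\to E\to\mathcal K\to0.$$
Apply Lemma 2.2 to the constant sequence $e_{11}$. We get $v$ with $v_k=\kappa[e_{11}]$ for all $k$, and these classes have infinite order by (2).

If $m$ is even, apply $\partial$ to the class just constructed in degree $m+1$. The components remain of infinite order by (K3) and Lemma 2.1. ∎

The next lemma says that homotopy invariance would permit sums of unbounded length.

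**Lemma 5.2.** *Let $B=\bigoplus_kB_k$, and suppose that $K_{m-1}(CB)$ is a torsion group. Let $v\in R_m(\bigoplus_kD_k)$. For each $k$, let $\varphi_{k,1},\dots,\varphi_{k,L_k}:D_k\to B_k$ be \*-homomorphisms, where the $L_k$ are arbitrary positive integers.*

*Then there are $w\in R_m(B)$ and an integer $q\ge1$ such that*
$$\pi_*w_k=q\sum_{l=1}^{L_k}(\pi\varphi_{k,l})_*v_k$$
*for every $k$ and every \*-homomorphism $\pi:B_k\to G$ with $G=M_k$ or $G=SM_k$.*

*Proof.* Fix $k$. Let $\iota_l$ be the endomorphism of a suspension that rescales a function to the interval $[(l-1)/L_k,\,l/L_k]$ and extends it by zero. The $\iota_l$ have orthogonal ranges, and each is homotopic to the identity. Put
$$\Psi_k=\sum_l\iota_l\circ S\varphi_{k,l}:SD_k\to SB_k.$$

Suspension commutes with $c_0$-sums, and \*-homomorphisms are contractive. So the $\Psi_k$ define a \*-homomorphism $\Psi:S(\bigoplus_kD_k)\to SB$.

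By (3), the cokernel of $\partial:R_m(B)\to R_{m-1}(SB)$ is torsion. Choose $w$ and $q\ge1$ with $\partial w=q\,\Psi_*\partial v$. Then, in $R_{m-1}(SG)$,
$$\partial\pi_*w_k=q\sum_l\big(\iota_l\circ S(\pi\varphi_{k,l})\big)_*\partial v_k=q\,\partial\sum_l(\pi\varphi_{k,l})_*v_k .$$
The second equality uses Lemma 2.1 for $SG$, which applies by (K3). Finally, $\partial$ is injective on $R_m(G)$, by Lemma 2.1 for $G$. ∎

In the other direction, every class has bounded algebraic complexity. The next lemma is a noncommutative form of the algebraic approximation used in [R90, FW, CT12].

Let $P$ be a finitely presented nonunital ring with generators $x_1,\dots,x_d$, where $d\ge1$. For $\varepsilon>0$, let $U(P,\varepsilon)$ be the universal C\*-algebra on these generators, subject to the relations of $P$ and to $\|x_i\|\le\varepsilon$. For $U=U(P,\varepsilon)$, the space
$$Z_k(U)=\operatorname{Hom}(U,M_k)\subset M_k^d=\mathbb R^{2dk^2}$$
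is a compact semialgebraic set containing $0$. In particular it is a finite polyhedron [BCR, Chapter 9].

**Lemma 5.3.** *There is a sequence of pairs $(U_\alpha,\zeta_\alpha)$, $\alpha\in\mathbb N$, with $U_\alpha$ of the form $U(P,\varepsilon)$ and $\zeta_\alpha\in R_m(U_\alpha)$, such that the following hold.*

1. *Each $Z_1(U_\alpha)$ is contractible.*
2. *For every sequence of C\*-algebras $B_k$ and every $w\in R_m(\bigoplus_kB_k)$, there is $\alpha$ such that, for all large $k$, we have $w_k=(\rho_k)_*\zeta_\alpha$ for some \*-homomorphism $\rho_k:U_\alpha\to B_k$.*

*Proof.* There are countably many pairs $(P,\xi)$, where $P$ is given by a finite presentation over $\mathbb Z$ and $\xi\in K_m(P)$. Fix such a pair.

The C\*-inductive limit of the algebras $U(P,\varepsilon)$ as $\varepsilon\to0$ is zero. By continuity of $K^{\rm top}$, the image of $\xi$ in $K_m^{\rm top}(U(P,\varepsilon))$ vanishes for small $\varepsilon$. By (1), the image of $\xi$ in $K_m(U(P,\varepsilon))$ then lifts to some $\zeta\in R_m(U(P,\varepsilon))$.

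Let $V\subset\mathbb C^d$ be the zero set of the relations of $P$. Then
$$Z_1(U(P,\varepsilon))=\{x\in V:\max_i|x_i|\le\varepsilon\}.$$
For small $\varepsilon$ this is a cone with vertex $0$, by semialgebraic triviality of the function $\max_i|x_i|$ on $V$ [BCR, §9.3]. For each $(P,\xi)$, choose one $\varepsilon$ small enough for both purposes, and one lift $\zeta$. This defines the sequence and proves assertion 1.

Now let $w\in R_m(B)$, where $B=\bigoplus_kB_k$. As a ring, $B$ is a filtered colimit of finitely presented nonunital rings. So the image of $w$ in $K_m(B)$ equals $\rho_*\xi$ for some pair $(P,\xi)$ and some ring homomorphism $\rho:P\to B$. Let $\varepsilon$ and $\zeta$ be the choices made for this pair.

There is $k_0$ such that $\|\rho(x_i)_k\|\le\varepsilon$ for all $i$ and all $k\ge k_0$. Hence $\rho$ induces a \*-homomorphism
$$\rho':U(P,\varepsilon)\to B'=\bigoplus_{k\ge k_0}B_k.$$
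Let $w'$ be the image of $w$ in $R_m(B')$. Then $w'-\rho'_*\zeta$ vanishes in $K_m(B')$. By (1), it comes from $K^{\rm top}_{m+1}(B')$, which is the algebraic direct sum of the groups $K^{\rm top}_{m+1}(B_k)$. So only finitely many of its components are nonzero. ∎

### 5.2. Even degrees

Let $n\le-4$ be even, so that $m$ is odd, and let $B_k=D_k=M_k$. Identify $R_m(M_k)$ with $\mathbb Z$ by (2).

By (K3) and Lemma 2.1, the function
$$Z_k(U_\alpha)\to\mathbb Z,\qquad\rho\mapsto\rho_*\zeta_\alpha,$$
is constant on path components. It therefore takes finitely many values. Choose $L_k$ larger than the absolute values of all of them, for all $\alpha\le k$.

Suppose that $K_n(CB)$ is torsion. Apply Lemma 5.2 to the class $v$ of Lemma 5.1, with every $\varphi_{k,l}$ equal to the identity. We obtain $w\in R_m(B)$ with $w_k=qL_kv_k$. Hence $|w_k|\ge L_k$ for all $k$.

On the other hand, Lemma 5.3 gives $|w_k|<L_k$ for all large $k$. This contradiction proves Theorem B(1). ∎

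### 5.3. Odd degrees

Here the finiteness of the set of components is replaced by a statement of Borsuk–Ulam type.

Let $Y=(S^2)^L$ with the diagonal circle action. Fix a meridian $\gamma:[0,1]\to S^2$ from the south pole to the north pole. For $\Lambda\subset\{1,\dots,L\}$, let $\gamma_\Lambda$ be the path in $Y$ whose $l$-th coordinate is $\gamma(t)$ for $l\in\Lambda$ and $\gamma(0)$ otherwise. The points $y_\Lambda=\gamma_\Lambda(1)$ are exactly the fixed points of $Y$.

We use Borel's localization theorem in the following form [Br, Chapter VII, §1]. Suppose that $\mathbb T$ acts with finitely many isotropy groups on a locally finite polyhedron $X$ of dimension at most $D$. Then restriction
$$H^j_{\mathbb T}(X;\mathbb Q)\to H^j_{\mathbb T}(X^{\mathbb T};\mathbb Q)$$
is an isomorphism for $j>D$. Cohomology here is Čech cohomology.

**Lemma 5.4.** *Let $\mathbb T$ act linearly on $\mathbb R^D$, with $D\ge1$. Let $Z\subset\mathbb R^D$ be an invariant compact semialgebraic set containing $0$, with $Z^{\mathbb T}$ contractible. Let $F:Y\to Z$ be a continuous equivariant map that sends all fixed points to $0$.*

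*If none of the based loops $F\circ\gamma_\Lambda$ with $\Lambda\ne\emptyset$ is null-homotopic, then $L\le D$.*

*Proof.* Replace $Z$ by the component of $0$, and let $X$ be its universal cover. The action of $\mathbb R$ on $Z$ lifts to $X$. The period $2\pi$ acts as a deck transformation that fixes the points over $0$, so it acts trivially. Thus $\mathbb T$ acts on $X$.

The fixed set $X^{\mathbb T}$ is the preimage of $Z^{\mathbb T}$. It is a disjoint union of copies of $Z^{\mathbb T}$, each containing exactly one point over $0$. Every other isotropy group of $X$ is contained in a finite isotropy group of $Z$, so only finitely many isotropy groups occur.

Since $Y$ is simply connected, $F$ lifts to a map $\tilde F:Y\to X$. This map is equivariant, by uniqueness of lifts on $\mathbb T\times Y$. By the hypothesis on the loops, the component $X_0$ of $X^{\mathbb T}$ that contains $\tilde F(y_\emptyset)$ contains no other point $\tilde F(y_\Lambda)$.

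Write $H^*_{\mathbb T}(\mathrm{pt};\mathbb Q)=\mathbb Q[u]$, with $\deg u=2$. By the localization theorem, some class in $H_{\mathbb T}^{2D}(X;\mathbb Q)$ restricts to $u^D$ on $X_0$ and to $0$ on the other components of $X^{\mathbb T}$. Its pullback $a\in H^{2D}_{\mathbb T}(Y;\mathbb Q)$ satisfies
$$\sum_\Lambda(-1)^{|\Lambda|}\,a|_{y_\Lambda}=u^D\ne0.\tag{8}$$

By the Leray–Hirsch theorem, the ring $H^*_{\mathbb T}(Y;\mathbb Q)$ is generated by $u$ and by classes $a_1,\dots,a_L$ of degree $2$, where $a_l$ is pulled back from the $l$-th sphere.

Suppose that $D<L$. Then every monomial of degree $2D$ omits some $a_l$. Its restrictions to $y_\Lambda$ and $y_{\Lambda\cup\{l\}}$ agree for all $\Lambda$, so its alternating sum vanishes. This contradicts (8). ∎

*Proof of Theorem B(2).* Let $n\le-5$ be odd, so that $m$ is even. Put $B_k=N_k$, $D_k=SM_k$ and $L_k=k^3$. Define $\varphi_{k,l}:SM_k\to N_k$ by
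$$\varphi_{k,l}(f)(y)=u_zf(t)u_z^*\qquad\text{if the $l$-th coordinate of $y$ is }z\cdot\gamma(t).$$
This is well defined and continuous in $y$, because $f(0)=f(1)=0$.

Define $\pi_\Lambda:N_k\to SM_k$ by $\pi_\Lambda(f)=f\circ\gamma_\Lambda$. Then $\pi_\Lambda\varphi_{k,l}$ is the identity if $l\in\Lambda$, and is zero otherwise.

Suppose that $K_n(CB)$ is torsion. Lemmas 5.1 and 5.2 give $w\in R_m(B)$ with
$$(\pi_\Lambda)_*w_k=q\,|\Lambda|\,v_k\ne0\qquad\text{for all }k\text{ and all }\Lambda\ne\emptyset.\tag{9}$$

By Lemma 5.3 there is a pair $(U,\zeta)$, where $U$ has $d$ generators, such that for all large $k$ we have $w_k=(\rho_k)_*\zeta$ for some $\rho_k:U\to N_k$. Fix such a $k$ with $k>2d$.

Let $\mathbb T$ act on $Z=Z_k(U)\subset\mathbb R^{2dk^2}$ by conjugation with $u_z$. The fixed points are the homomorphisms into the diagonal matrices. Hence $Z^{\mathbb T}=Z_1(U)^k$, which is contractible. The map
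$$F:Y_k\to Z,\qquad F(y)=\mathrm{ev}_y\circ\rho_k,$$
is continuous and equivariant, and it sends the fixed points to $0$.

A based null-homotopy of $F\circ\gamma_\Lambda$ would be a homotopy from $\pi_\Lambda\rho_k:U\to SM_k$ to the zero homomorphism. By (K3) and Lemma 2.1, it would give $(\pi_\Lambda)_*w_k=0$. For $\Lambda\neq\emptyset$ this is excluded by (9).

Lemma 5.4 now gives $k^3\le2dk^2$, contrary to the choice of $k$. ∎
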